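\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}{Example}

\newcommand{\rr}{\mathbb R}
\newcommand{\ee}{\mathbb E}
\newcommand{\HH}{\mathsf H}
\newcommand{\EE}{\mathcal E}
\newcommand{\vep}{\varepsilon}
\newcommand{\oS}{\overline\Sigma_V}
\newcommand{\rls}{\rho_{LS}}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Log-Sobolev inequalities for non-convex $\beta$-ensembles]{Uniform logarithmic Sobolev inequalities for $\beta$-ensembles and matrix models with non-convex potentials}
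\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all smooth potentials $V$, uniformly convex at infinity, for which the $\beta$-ensemble with $N$ particles has a log-Sobolev constant of the optimal order $N$. The condition is that an explicit function $R_V$, built from the equilibrium measure, has no multiple real zero. It allows arbitrarily many wells, and for $V(x)=x^4/4+cx^2/2$ it reads $c>-2$. The same condition characterizes the free log-Sobolev inequality. It also yields a log-Sobolev inequality for weakly coupled non-convex multi-matrix models, uniform in both the size and the number of the matrices. We follow the strategy of Guillin, Liu, Wu and Zhang \cite{GLWZ} for mean field systems, in which the one-particle part and the off-diagonal part of the Hessian are treated separately.
\end{abstract}

\maketitle

\section{Introduction}

Logarithmic Sobolev inequalities are a basic tool of random matrix theory. They give concentration of the spectrum \cite{AGZ}, relaxation of Dyson's Brownian motion and, in the large $N$ limit, the functional inequalities of free probability \cite{Biane,HPU}. For a probability measure $P$ on a Euclidean space, write $\EE_P(f)=\int|\nabla f|^2dP$ and $\ent_P(f^2)=\int f^2\log(f^2/\int f^2dP)\,dP$. We denote by $\rls(P)$ the largest constant such that
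\begin{equation}\label{LSI}
\rls(P)\ent_P(f^2)\le 2\,\EE_P(f)
\end{equation}
for all bounded Lipschitz $f$. This implies the Poincar\'e inequality $\rls(P)\var_P(f)\le\EE_P(f)$; see \cite{BGL}.

Our main object is the $\beta$-ensemble with potential $V$ and parameter $\beta>0$. It is the probability measure $P_N=Z_N^{-1}e^{-H_N}dx$ on the chamber $\Delta_N=\{x_1<\dots<x_N\}$, where
\begin{equation}\label{HN}
H_N(x)=\frac\beta2\Big(N\sum_{i=1}^NV(x_i)-\sum_{i\ne j}\log|x_i-x_j|\Big).
\end{equation}
For $\beta=2$ it is the law of the eigenvalues of a Hermitian matrix with density proportional to $e^{-N\tr V(X)}$. If $V''\ge\kappa>0$, the Bakry--\'Emery criterion gives $\rls(P_N)\ge\beta\kappa N/2$, with equality for quadratic $V$; see Chafa\"i and Lehec \cite{CL}. If $V$ is not convex, the bounded perturbation argument loses a factor $e^{-CN^2}$. This raises the question:
\begin{center}
\emph{for which potentials is $\rls(P_N)$ of order $N$?}
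\end{center}

To our knowledge, a bound of this order was not known even for the quartic double well. In their proof of universality for non-convex potentials, Bourgade, Erd\H os and Yau \cite{BEY} avoid the question by passing to a convexified measure with the same local statistics.

The corresponding question at $N=\infty$ goes back to Biane and Speicher \cite{BS}, who introduced the free Fokker--Planck equation and observed that deep wells prevent convergence to equilibrium. The free log-Sobolev and Talagrand inequalities of \cite{Biane,HPU} and the exponential convergence of Li, Li and Xie \cite{LLX} assume uniform convexity, and the double well is raised as a problem in \cite{LLX}. For $V=x^4/4+cx^2/2$, Donati-Martin, Groux and Ma\"ida \cite{DGM} proved convergence without a rate when $c\ge-2$, and Mustapha \cite{Mus} obtained an exponential rate for small $|c|$. For general potentials, Ma\"ida and Maurel-Segala \cite{MM} proved a transport inequality for the distance $W_1$. For several matrices, functional inequalities have likewise relied on convexity, possibly after a cutoff on the norm \cite{GM,GS}.

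Much more is known in the mean field scaling, which corresponds to $\beta$ of order $1/N$. There Guillin, Liu, Wu and Zhang \cite{GLWZ} removed convexity by separating its two uses. For a single particle it suffices to have a contraction in a distorted metric. That metric is found by solving a one-dimensional differential equation whose coefficient is the dissipativity of the drift (the Lipschitzian spectral gap of \cite{Wu}). The interaction then enters only through the off-diagonal blocks of the Hessian: either as a quadratic form, following Ledoux \cite{Led}, or through their norms, following Zegarlinski \cite{Zeg}. Letting $N\to\infty$ gives nonlinear inequalities. Recent work in that scaling treats Coulomb interactions \cite{BM,GLNW,Ros} and the converse passage from the nonlinear inequality to the particles \cite{Mon}. These results do not cover \eqref{HN} with fixed $\beta$, where each particle is at temperature $1/N$.

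We answer the question by carrying the separation of \cite{GLWZ} over to this scaling. The distorted metric is now built from the drift of one particle in the equilibrium field of the others. Near the support of the equilibrium measure it is the change of variables used by Shcherbina \cite{Shch} and by Bekerman, Figalli and Guionnet \cite{BFG} to prove universality. We extend it to the whole line, so that it also controls outliers. It creates a smooth pair interaction which is not small, but whose off-diagonal Hessian is dominated, as a quadratic form, by the Hessian of the Gaussian ensemble. This gives convexity whenever the empirical measure is near equilibrium. A maximum principle shows that no trap exists elsewhere.

Section 2 states the assumptions and the results. Section 3 studies the equilibrium problem and constructs the metric. The uniform log-Sobolev inequality is proved in Section 4 and extended to several matrices in Section 5. Section 6 contains the limit $N\to\infty$ and the necessity of our condition.

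\section{Main results}

\subsection{Framework and main assumptions}
We always assume:
\begin{enumerate}
\item[(H1)] $V\in C^\infty(\rr)$ and $\liminf_{|x|\to\infty}V''(x)>0$.
\end{enumerate}
We write $\varphi^{[1]}(x,y)=\frac{\varphi(x)-\varphi(y)}{x-y}$, extended by $\varphi'$ on the diagonal, and $\HH\nu(x)=\mathrm{p.v.}\int\frac{d\nu(y)}{x-y}$. The empirical measure of $x\in\rr^N$ is $m_x=\frac1N\sum_i\delta_{x_i}$, and $W_p$ is the $L^p$-Wasserstein distance. The semicircle law and its density $\frac1{2\pi}\sqrt{(4-y^2)^+}$ are both denoted by $\sigma$.

The energy of a probability measure $\nu$ on $\rr$ is
\[
\Sigma_V(\nu)=\iint\Big(\frac{V(x)+V(y)}2-\log|x-y|\Big)d\nu(x)d\nu(y).
\]
It is weakly lower semicontinuous and has a unique minimizer $\mu_V$, which is compactly supported. The minimizer is characterized by the following property \cite[Section 2.6]{AGZ}: for some constant $C_V$, the effective potential
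\[
U(x)=V(x)-2\int\log|x-y|\,d\mu_V(y)-C_V
\]
is nonnegative and vanishes on the support. Define the smooth function
\begin{equation}\label{R}
R_V(x)=V'(x)^2-4\int (V')^{[1]}(x,y)\,d\mu_V(y).
\end{equation}
It is a polynomial when $V$ is. It is classical \cite{DKM}, and recalled in Lemma \ref{lem-crit}, that
\begin{equation}\label{curve}
d\mu_V=\frac1{2\pi}\sqrt{R_V^-}\,dx,\qquad |U'|=\sqrt{R_V^+},
\end{equation}
where $R_V^\pm$ are the positive and negative parts. Our main condition is:
\begin{enumerate}
\item[(H2)] \textbf{(Dissipativity of one particle at equilibrium)} $R_V$ has no multiple real zero: there is no $x\in\rr$ with $R_V(x)=R_V'(x)=0$.
\end{enumerate}
By Lemma \ref{lem-unique}, (H2) forces $\supp\mu_V$ to be an interval $[a,b]$. The density is then positive inside and vanishes like a square root at the ends, and at every outside point the drift $-U'$ points strictly towards $[a,b]$.

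\subsection{Uniform log-Sobolev inequality for $\beta$-ensembles}

\begin{thm}\label{thm1}
Assume (H1) and let $\beta>0$.
\begin{enumerate}
\item If (H2) holds, there is $c_0=c_0(V,\beta)>0$ such that $\rls(P_N)\ge c_0N$ for all $N\ge1$.
\item If (H2) fails, then $\rls(P_N)/N\to0$ as $N\to\infty$.
\end{enumerate}
\end{thm}

Part (1) is proved in \S4 and part (2) in \S6. A first consequence is that linear statistics have Gaussian tails at scale one, with no smoothness beyond the Lipschitz property.

\begin{cor}
Assume (H1) and (H2). Let $\varphi$ be $1$-Lipschitz and $F=\sum_i\varphi(x_i)$. Then for all $N\ge1$ and $t>0$,
\[
\var_{P_N}(F)\le 1/c_0,\qquad P_N\big(|F-P_N(F)|\ge t\big)\le2e^{-c_0t^2/2}.
\]
\end{cor}

\begin{proof}
Since $|\nabla F|^2\le N$, this follows from the Poincar\'e inequality and Herbst's argument.
\end{proof}

\begin{exa}\label{exa1}\textbf{(Double well)}
Let $V(x)=x^4/4+cx^2/2$. For $c>-2$,
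\[
R_V(x)=(x^2+c+b^2/2)^2(x^2-b^2),\qquad 3b^4+4cb^2=16,
\]
and $c+b^2/2>0$. For $c\le-2$, $R_V(x)=x^2((x^2+c)^2-4)$. So for every $\beta>0$, the constant $\rls(P_N)$ is of order $N$ if and only if $c>-2$. The Bakry--\'Emery criterion requires $c>0$.
\end{exa}

\begin{exa}\textbf{(Many wells)}
Let $M$ be smooth, positive and constant outside a compact set, with $\int M\,d\sigma=1$. Define $V$ by
\[
V'(x)=xM(x)-2\int M^{[1]}(x,y)\,d\sigma(y).
\]
Then $V'-2\HH(M\sigma)=\sgn(x)M(x)\sqrt{(x^2-4)^+}$. Hence $\mu_V=M\sigma$ and $R_V=M^2(x^2-4)$, and (H1), (H2) hold. If $M$ is proportional to $1+\frac12\cos nx$ on $[-2,2]$, then on compact subsets of $(-2,2)$ we have $V'(x)=x+\frac12\sqrt{4-x^2}\sin nx+o(1)$ as $n\to\infty$. So $V$ may have arbitrarily many local minima.
\end{exa}

\begin{rmk}
Condition (H2) is stronger than the usual one-cut regularity. Indeed, one can modify $x^2/2$ on $[3,4]$ so that $U$ stays positive there but acquires a critical point. Then $\mu_V$ is still $\sigma$, while (H2) fails.
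\end{rmk}

\begin{rmk}
Two steps of the proof use compactness, so $c_0$ is not explicit, in contrast with the constants of \cite{GLWZ}. We make no claim about the necessity of (H2) for the Poincar\'e inequality alone.
\end{rmk}

\subsection{Uniform log-Sobolev inequality for multi-matrix models}
We equip the $N\times N$ Hermitian matrices with the Euclidean norm $|X|=(\tr X^2)^{1/2}$, and write $\|X\|$ for the operator norm. Assume (H2), fix $\ell>\max(|a|,|b|)$, and let $B_N=\{\|X\|\le\ell\}$. A cutoff of this kind is customary for general polynomial couplings \cite{GM,FG}. For $W\in C^2(B_N^k)$, consider the probability measure on $B_N^k$
\[
dP_{N,k}=\frac1Z\exp\Big(-N\sum_{i=1}^k\tr V(X_i)-NW(X_1,\dots,X_k)\Big)dX_1\cdots dX_k .
\]

\begin{thm}\label{thm2}
Assume (H1) and (H2). There are $\vep,c_1>0$, depending only on $V$ and $\ell$, with the following property. Suppose that on $B_N^k$:
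\begin{enumerate}
\item $\|\nabla_iW\|\le\vep$ for all $i$;
\item $|\nabla^2_{ij}W(Y,Y')|\le\kappa_{ij}|Y||Y'|$ for all $i,j$ and all Hermitian $Y,Y'$, where $(\kappa_{ij})$ is symmetric and $\max_i\sum_j\kappa_{ij}\le\vep$.
\end{enumerate}
Then $\rls(P_{N,k})\ge c_1N$, whatever the values of $N$ and $k$.
\end{thm}

Neither $W$ nor the test functions need be invariant under conjugation.

\begin{exa}
Let $p$ be a self-adjoint polynomial in two noncommuting variables. By H\"older's inequality for traces, the theorem applies to $W=t\sum_{i\sim j}\tr p(X_i,X_j)$ on any graph of degree at most $D$, provided $|t|\le t_0(V,\ell,p)/D$. This includes the mean field coupling. With $V$ as in Example \ref{exa1}, it also includes the lattice matrix $\phi^4$ model with cutoff and weak hopping, for every $c>-2$.
\end{exa}

\subsection{Free functional inequalities and convergence of the free Fokker--Planck equation}
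Put $\oS(\nu)=\Sigma_V(\nu)-\Sigma_V(\mu_V)$. The free Fisher information is
\[
I_V(\nu)=\int(V'-2\HH\nu)^2d\nu
\]
if $\nu$ has a density in $L^3(\rr)$ and $V'\in L^2(\nu)$, and $+\infty$ otherwise. The free Fokker--Planck equation is
\[
\partial_t\nu_t=\partial_x\big(\nu_t\,(V'-2\HH\nu_t)\big).
\]
We call a solution \emph{dissipative} if $\Sigma_V(\nu_t)+\int_s^tI_V(\nu_u)du\le\Sigma_V(\nu_s)<\infty$ for all $0\le s\le t$. For the laws of free diffusions, this is the entropy dissipation formula of \cite{BS}.

\begin{thm}\label{thm3}
Assume (H1). The free log-Sobolev inequality
\begin{equation}\label{freeLSI}
2\rho\,\oS(\nu)\le I_V(\nu)\quad\text{for all probability measures }\nu
\end{equation}
holds with some $\rho>0$ if and only if (H2) holds. In that case, for any $\beta>0$, one can take
\begin{equation}\label{rho}
\rho=\limsup_{N\to\infty}\frac{2\rls(P_N)}{\beta N},
\end{equation}
and with this constant:
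\begin{enumerate}
\item $\rho\,W_2^2(\nu,\mu_V)\le2\,\oS(\nu)$ for all $\nu$;
\item every dissipative solution satisfies
\[
\frac\rho2W_2^2(\nu_t,\mu_V)\le\oS(\nu_t)\le e^{-2\rho t}\,\oS(\nu_0),\qquad t\ge0.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
For the double well this gives an exponential rate in the whole range $c>-2$. At $c=-2$, where \cite{DGM} still proves convergence, \eqref{freeLSI} is false.
\end{rmk}

\section{Critical measures and the one-particle metric}

Let $J$ be either $\rr$ or an interval $[-\ell,\ell]$. Let $\mathcal T_J$ be the set of $\varphi\in C_c^\infty(\rr)$ that vanish at the endpoints of $J$, if there are any. Put
\[
A_\varphi(\nu)=\int V'\varphi\,d\nu-\iint\varphi^{[1]}\,d\nu\,d\nu .
\]
A probability measure $\nu$ on $J$ is \emph{critical} if $A_\varphi(\nu)=0$ for all $\varphi\in\mathcal T_J$. Differentiating $\Sigma_V((\mathrm{id}+t\varphi)_\#\mu_V)$ at $t=0$ shows that $\mu_V$ is critical on $\rr$.

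\begin{lem}\label{lem-crit}
A critical measure $\nu$ has no atoms. There is a smooth function $R_\nu$ on the interior of $J$ such that, on this interior,
\[
d\nu=\frac1{2\pi}\sqrt{R_\nu^-}\,dx,\qquad|V'-2\HH\nu|=\sqrt{R_\nu^+}.
\]
In particular $V'=2\HH\nu$ at every point of $\supp\nu$ interior to $J$. If $J=\rr$, then $R_\nu$ is given by \eqref{R} with $\nu$ in place of $\mu_V$.
\end{lem}

\begin{proof}
For $z=x+it$ with $t>0$, let $\varphi_z(y)=(z-y)^{-1}$ and $G(z)=\int\varphi_z\,d\nu$. We first compute $e(z):=A_{\varphi_z}(\nu)$.

Suppose $J=\rr$. Let $\chi\ge0$ be a smooth cutoff equal to $1$ near $0$, and let $\psi$ be smooth and equal to $\sgn$ outside a compact set. Testing with $\psi\chi(\cdot/n)$ and using Fatou's lemma gives $V'\in L^1(\nu)$. Testing with $\varphi_z\chi(\cdot/n)$ then gives $e(z)=0$.

Suppose $J=[-\ell,\ell]$. The linear form $\varphi\mapsto A_\varphi(\nu)$ vanishes whenever $\varphi(\pm\ell)=0$. Hence $e(z)=\alpha_+/(z-\ell)+\alpha_-/(z+\ell)$ with real $\alpha_\pm$.

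Since $\iint\varphi_z^{[1]}d\nu d\nu=G(z)^2$, in both cases
\[
\big(2G(z)-V'(x)\big)^2=V'(x)^2-4\int\frac{V'(x)-V'(y)}{z-y}\,d\nu(y)-4e(z).
\]
The integrand is bounded by $C(1+|V'(y)|)$, locally uniformly in $x$. So $G$ stays bounded as $t\to0$, locally uniformly for $x$ interior to $J$, and $G=O(t^{-1/2})$ at the endpoints. Therefore $\nu$ has no atoms and has a locally bounded density in the interior.

By dominated convergence, the right side tends to the smooth real function
\[
R_\nu(x)=V'(x)^2-4\int(V')^{[1]}(x,y)d\nu(y)-4e(x).
\]
Thus $2|\mathrm{Im}\,G|\to\sqrt{R_\nu^-}$ and $|2\,\mathrm{Re}\,G-V'|\to\sqrt{R_\nu^+}$. The first limit identifies the density. The density is then locally H\"older continuous, so $\mathrm{Re}\,G(x+it)\to\HH\nu(x)$ at every interior point.
\end{proof}

This proves \eqref{curve}, and shows that $U\in C^1$ with $U'=V'-2\HH\mu_V$. Although (H2) refers only to $\mu_V$, it excludes all other critical measures. The proof is a maximum principle for distribution functions, in the spirit of the comparison principle of \cite{BDLL}.

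\begin{lem}\label{lem-unique}
Assume (H2). Then $R_V$ has exactly two zeros $a<b$, and $\supp\mu_V=[a,b]$. Moreover $U'=\sqrt{R_V}$ on $[b,\infty)$ and $U'=-\sqrt{R_V}$ on $(-\infty,a]$. If $[a,b]$ is interior to $J$, every critical measure on $J$ equals $\mu_V$.
\end{lem}

\begin{proof}
We have $U'(x)\to\pm\infty$ as $x\to\pm\infty$, so $R_V>0$ near infinity. Its zeros are simple, hence finite in number, and $\supp\mu_V$ is a finite union of intervals outside which $R_V>0$. In a bounded gap between two such intervals, Rolle's theorem would give a zero of $U'$, contrary to \eqref{curve}. This proves the first assertions.

Let $\nu$ be critical and $\xi(x)=(\mu_V-\nu)((-\infty,x])$. This function is absolutely continuous and tends to $0$ at $\pm\infty$. Suppose that $\max\xi>0$, and let $x_0$ be the largest maximizer. Then $a<x_0<\sup J$. Also $x_0\in\supp\nu$, because $\xi$ is nondecreasing near any point outside $\supp\nu$. By Lemma \ref{lem-crit},
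\[
2\HH(\mu_V-\nu)(x_0)=2\HH\mu_V(x_0)-V'(x_0)=-U'(x_0)\le0 .
\]
On the other hand, $\xi'$ is H\"older continuous near $x_0$ and $\xi'(x_0)=0$. Integration by parts gives
\[
\HH(\mu_V-\nu)(x_0)=\int_\rr\frac{\xi(x_0)-\xi(y)}{(x_0-y)^2}\,dy>0,
\]
a contradiction. If $\min\xi<0$, the same argument applies to the smallest minimizer, which lies in $\supp\nu$ and to the left of $b$. Hence $\xi=0$.
\end{proof}

We now construct the metric. Let $U_0$ be the effective potential of $y^2/2$. It vanishes on $[-2,2]$, and $U_0'(y)=\sgn(y)\sqrt{y^2-4}$ outside.

\begin{lem}\label{lem-metric}
Assume (H2). There is a smooth increasing diffeomorphism $\zeta$ of $\rr$, affine near $\pm\infty$, such that $\zeta_\#\sigma=\mu_V$ and such that
\[
\widetilde V(y):=\frac{y^2}2+U(\zeta(y))-U_0(y)
\]
is smooth, equals $y^2/2$ on $[-4,4]$, and satisfies $\widetilde V''\ge\frac12$ on $\rr$.
\end{lem}

\begin{proof}
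Let $S(x)=\int_a^x\sqrt{|R_V|}$ and $S_0(y)=\int_{-2}^y\sqrt{|u^2-4|}\,du$. These are increasing homeomorphisms of $\rr$, and $S(b)=2\pi=S_0(2)$. Put $\eta_0=S_0^{-1}\circ S$. By \eqref{curve} and Lemma \ref{lem-unique},
\[
(\eta_0)_\#\mu_V=\sigma,\qquad U=U_0\circ\eta_0 .
\]
The map $\eta_0$ is smooth with positive derivative off $\{a,b\}$. Near $b$, write $R_V(x)=(x-b)h(x)$ with $h$ smooth and positive. With $\Psi(u)=\sgn(u)|u|^{3/2}$, we have
\[
S(x)-2\pi=\Psi\Big((x-b)\Big[\int_0^1\sqrt{u\,h(b+u(x-b))}\,du\Big]^{2/3}\Big).
\]
So $S-2\pi$ is $\Psi$ composed with a smooth local diffeomorphism. The same holds for $S_0-2\pi$ near $2$. Hence $\eta_0$ is smooth at $b$ with positive derivative. The point $a$ is treated in the same way.

It remains to modify $\eta_0$ far away. For a smooth $q>0$, let $\eta'=q^{-1/2}$ and $\zeta=\eta^{-1}$. At points where $\zeta\notin[a,b]$,
\[
(U\circ\zeta)''=(Tq)\circ\zeta,\qquad Tq:=U''q+\tfrac12U'q' .
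\]
In particular $q_0=(\eta_0')^{-2}$ satisfies $Tq_0=U_0''\circ\eta_0\ge1$ off $[a,b]$.

Since $U''\ge V''$ off $[a,b]$, we can choose $\kappa>0$ and $x_*>\max(|a|,|b|)$ such that $U''\ge\kappa$ and $|\eta_0|\ge4$ for $|x|\ge x_*$. Let $\chi$ be smooth and nonincreasing in $|x|$, equal to $1$ for $|x|\le x_*$ and to $0$ for $|x|\ge x_*+1$. Set
\[
q=\chi q_0+(1-\chi)\Lambda,\qquad\Lambda=\max\Big(\kappa^{-1},\max_{|x|\le x_*+1}q_0\Big).
\]
Since $U'\chi'\le0$, for $|x|\ge x_*$ we get
\[
Tq=\chi\,Tq_0+(1-\chi)\Lambda U''+\tfrac12U'\chi'(q_0-\Lambda)\ge1 .
\]
Let $\eta$ be the primitive of $q^{-1/2}$ that equals $\eta_0$ on $[-x_*,x_*]$, and let $\zeta=\eta^{-1}$. Then $\widetilde V=y^2/2$ on $\eta([-x_*,x_*])\supset[-4,4]$. Outside this interval $U_0''\le3/2$, so $\widetilde V''\ge1+1-\frac32$.
\end{proof}

\section{Uniform log-Sobolev inequality: proof of Theorem \ref{thm1}(1)}

Throughout this section we assume (H2), and $\zeta$ is the map of Lemma \ref{lem-metric}. With Section 5 in view, we treat two models at once. Each is a probability measure $P\propto e^{-H}dx$ on a convex set.
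\begin{enumerate}
\item[(B)] $P=P_N$ on $\Delta_N$. Here we set $J=\rr$ and $\vep=0$.
\item[(M)] $H(X)=N\tr V(X)+NW(X)$ on $B_N$, where $\|\nabla W\|\le\vep$ and $|\nabla^2W(Y,Y)|\le\vep|Y|^2$ for some $\vep\le1$. Here we set $J=[-\ell,\ell]$ and $\beta=2$, and $x$ denotes the ordered spectrum of $X$.
\end{enumerate}
Recall that $X\mapsto x$ is $1$-Lipschitz. The constants $c,C>0$ may change from line to line, but depend only on $V,\beta,\ell$.

\begin{prop}\label{prop-main}
There are $\vep_0,c>0$ such that $\rls(P)\ge cN$ in both models, for all $N\ge1$ and $\vep\le\vep_0$.
\end{prop}

We use four standard facts.
\begin{enumerate}
\item[(F1)] (Bakry--\'Emery; \cite{BGL}, \cite[Chapter 30]{Vil}.) Let $P\propto e^{-H}d\mathrm{vol}$ on an open convex set, or on the product of such a set with a compact Riemannian manifold. If $\mathrm{Ric}+\Hess H\ge\rho>0$, then $\rls(P)\ge\rho$.
\item[(F2)] (HWI inequality; \cite{OV}, \cite[Chapter 30]{Vil}.) Let $P\propto e^{-H}dx$ on a convex set, with finite second moment and $\Hess H\ge-K$, where $K\ge0$. If $\int f^2dP=1$, then
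\[
\ent_P(f^2)\le2W_2(f^2P,P)\,\EE_P(f)^{1/2}+\tfrac K2W_2^2(f^2P,P).
\]
\item[(F3)] (\cite{OV,BGL01}.) If $\int f^2dP=1$, then $\rls(P)W_2^2(f^2P,P)\le2\ent_P(f^2)$.
\item[(F4)] (Rothaus; \cite[Section 5.1]{BGL}.) For every constant $s$, $\ent_P((h+s)^2)\le\ent_P(h^2)+2\int h^2dP$.
\end{enumerate}

\subsection{The Hessian near equilibrium}
Let $L=\log\zeta^{[1]}$. Since $\zeta^{[1]}(y,z)=\int_0^1\zeta'(uy+(1-u)z)du$, the function $L$ and all its derivatives are bounded. Off the diagonal,
\begin{equation}\label{L12}
\partial_1\partial_2L(y,z)=\frac{\zeta'(y)\zeta'(z)}{(\zeta(y)-\zeta(z))^2}-\frac1{(y-z)^2}.
\end{equation}
Because $\zeta_\#\sigma=\mu_V$, the function $V\circ\zeta-2\int L(\cdot,z)d\sigma(z)$ equals $\widetilde V$ up to a constant. So in the coordinates $y_i=\zeta^{-1}(x_i)$, the measure $P_N$ has density proportional to $e^{-\widetilde H}$ on $\Delta_N$, where
\begin{align*}
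\widetilde H(y)={}&\frac\beta2\Big(N\sum_i\widetilde V(y_i)-\sum_{i\ne j}\log|y_i-y_j|-N^2\iint L\,d(m_y-\sigma)^{\otimes2}\Big)\\
&+\Big(\frac\beta2-1\Big)\sum_i\log\zeta'(y_i).
\end{align*}
The one-particle potential is now uniformly convex. The next lemma controls the new interaction.

\begin{lem}\label{lem-hess}
There are $r,c>0$ and $N_0$ such that $\Hess\widetilde H(y)\ge cN$ whenever $N\ge N_0$, $y\in\Delta_N$ and $W_1(m_y,\sigma)<r$.
\end{lem}

\begin{proof}
Let $w\in\rr^N$ with $|w|^2=N$, and view it as the function $y_i\mapsto w_i$, so that $\int w^2dm_y=1$. Differentiating twice gives
\begin{align*}
\frac{2\Hess\widetilde H(w,w)}{\beta N^2}={}&\int\widetilde V''w^2dm_y+\frac1{N^2}\sum_{i\ne j}\frac{(w_i-w_j)^2}{(y_i-y_j)^2}-2\iint\partial_1\partial_2L\,d(wm_y)^{\otimes2}\\
&-\frac2N\sum_iw_i^2\int\partial_1^2L(y_i,z)\,d(m_y-\sigma)(z)+O(N^{-1}).
\end{align*}
The second line is $O(W_1(m_y,\sigma)+N^{-1})$. So if the lemma fails, there are empirical measures $m_n\to\sigma$ and functions $w_n$ with $\int w_n^2dm_n=1$, along which the first line of the right side has $\limsup\le0$.

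\emph{Step 1: passage to the limit.} By the Cauchy--Schwarz inequality, the signed measures $w_nm_n$ are bounded and tight. Along a subsequence they converge narrowly to a measure $w\sigma$ with $\int w^2d\sigma\le1$.

We use the following lower semicontinuity. If $\lambda_n\to\lambda$ and $u_n\lambda_n\to u\lambda$ narrowly, and $k\ge0$ is continuous, then $\liminf\int ku_n^2d\lambda_n\ge\int ku^2d\lambda$. This holds because $\int ku^2d\lambda=\sup_{\psi\in C_c}\int k(2u\psi-\psi^2)d\lambda$.

Apply it first on $\rr$ with $k=\widetilde V''-\frac12$, which equals $\frac12$ on $[-2,2]$. Apply it next on $\rr^2$ with $u_n=w_n(y)-w_n(z)$ and
\[
k_t(y,z)=\frac1{(y-z)^2+t^2},\qquad t>0.
\]
The term containing $\partial_1\partial_2L$ converges. Writing $g(y)=w(y)\sigma(y)$, we obtain
\begin{equation}\label{limit}
0\ge\frac12\Big(1-\int w^2d\sigma\Big)+Q_t-2\iint\partial_1\partial_2L(y,z)\,g(y)g(z)\,dydz,
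\end{equation}
where
\[
Q_t=\int w^2d\sigma+\iint(w(y)-w(z))^2k_t\,d\sigma d\sigma .
\]

\emph{Step 2: a lower bound for $Q_t$.} We have the pointwise identity
\[
(g(y)-g(z))^2=(w(y)-w(z))^2\sigma(y)\sigma(z)+(\sigma(y)-\sigma(z))\big((w^2\sigma)(y)-(w^2\sigma)(z)\big).
\]
The Stieltjes transform of $\sigma$ at $\omega=y+it$ is $\frac12(\omega-i\sqrt{4-\omega^2})$. So for $|y|\le2$,
\[
\int_\rr(\sigma(y)-\sigma(z))k_t(y,z)\,dz=\frac12-\frac{\mathrm{Re}\sqrt{4-\omega^2}-\sqrt{4-y^2}}{2t}\le\frac12,
\]
since $\mathrm{Re}\sqrt{4-\omega^2}\ge\sqrt{\mathrm{Re}(4-\omega^2)}\ge\sqrt{4-y^2}$. Integrating the identity against $k_t$ and using symmetry, we get
\[
Q_t\ge\iint_{\rr^2}(g(y)-g(z))^2k_t\,dydz .
\]

\emph{Step 3: the off-diagonal term.} By \eqref{L12}, $|\partial_1\partial_2L|\le C/(1+(y-z)^2)$. Also $\int\partial_1\partial_2L(y,z)dz=0$, because $\partial_1L(y,z)\to0$ as $|z|\to\infty$. Since $g\in L^2(\rr)$, it follows that
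\[
-2\iint\partial_1\partial_2L\;g(y)g(z)\,dydz=\iint(g(y)-g(z))^2\,\partial_1\partial_2L\,dydz .
\]
Insert Steps 2 and 3 in \eqref{limit} and let $t\downarrow0$. By monotone convergence and \eqref{L12},
\[
0\ge\frac12\Big(1-\int w^2d\sigma\Big)+\iint_{\rr^2}(g(y)-g(z))^2\frac{\zeta'(y)\zeta'(z)}{(\zeta(y)-\zeta(z))^2}\,dydz .
\]
Both terms are nonnegative, so both vanish. The second forces the compactly supported function $g$ to be a.e.\ constant, hence zero. The first then equals $\frac12$, a contradiction.
\end{proof}

Fix this $r$. In both models define
\[
d=W_1\big((\zeta^{-1})_\#m_x,\sigma\big),\qquad\mathcal G=\{d<r\}.
\]
The function $d$ is $CN^{-1/2}$-Lipschitz, and $P(\mathcal G)>0$ for large $N$.

\begin{lem}\label{lem-local}
If $N$ is large and $\vep$ is small, then $\rls(P(\cdot\,|\mathcal G))\ge cN$.
\end{lem}

\begin{proof}
On the line, $W_1$ is the $L^1$ distance between quantile functions, and the quantile function of $m_y$ is linear in $y\in\Delta_N$. So the set $\widetilde{\mathcal G}$ of $y\in\Delta_N$ such that $W_1(m_y,\sigma)<r$ and all $\zeta(y_i)$ are interior to $J$ is open and convex. In model (B), the claim follows from Lemma \ref{lem-hess}, (F1) and the boundedness of $\zeta'$.

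In model (M), Weyl's integration formula shows that $P(\cdot\,|\mathcal G)$ is the image, under $X(y,u)=u\diag(\zeta(y_i))u^*$, of the probability measure proportional to
\[
\exp\big(-\widetilde H(y)-NW(X(y,u))\big)\,dy\,du\quad\text{on }\widetilde{\mathcal G}\times SU(N).
\]
With the Hilbert--Schmidt metric, $SU(N)$ has Ricci curvature $N/2$ \cite[Appendix F]{AGZ}. Along the geodesic $(y+tw,ue^{tA})$ we have, at $t=0$,
\begin{align*}
u^*\dot Xu&=\diag(\zeta'(y_i)w_i)+[A,\diag x],\\
u^*\ddot Xu&=\diag(\zeta''(y_i)w_i^2)+2[A,\diag(\zeta'(y_i)w_i)]+[A,[A,\diag x]].
\end{align*}
Since $|x_i|\le\ell$, both $|\dot X|^2$ and the trace norm of $\ddot X$ are at most $C(|w|^2+|A|^2)$. Hence the map $X$ is $C$-Lipschitz, and
\[
\Big|\frac{d^2}{dt^2}W(X)\Big|=\big|\nabla^2W(\dot X,\dot X)+\tr(\nabla W\,\ddot X)\big|\le C\vep(|w|^2+|A|^2).
\]
For small $\vep$, Lemma \ref{lem-hess} and (F1) give the claim.
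\end{proof}

\subsection{Estimates away from equilibrium}

\begin{lem}\label{lem-far}
If $N$ is large and $\vep$ is small, then for all bounded Lipschitz $f$,
\begin{align}
\int_{\{d\ge r/2\}}f^2dP&\le\frac12\int f^2dP+\frac C{N^3}\,\EE_P(f),\label{hardy}\\
\ent_P(f^2)&\le\frac CN\,\EE_P(f)+CN^2\int f^2dP.\label{defective}
\end{align}
\end{lem}

\begin{proof}
Normalize $\int f^2dP=1$ and write $\EE=\EE_P(f)$. For $\varphi\in\mathcal T_J$, consider the vector field $v=(\varphi(x_i))_i$ in model (B), and $v=\varphi(X)$ in model (M). Its flow preserves the domain. Hence, for bounded Lipschitz $F$,
\begin{equation}\label{ibp}
\int F\,(v\cdot\nabla H-\dv v)\,dP=\int v\cdot\nabla F\,dP .
\end{equation}
In model (M) we have $\dv v=\sum_{i,j}\varphi^{[1]}(x_i,x_j)$. Therefore
\[
v\cdot\nabla H-\dv v=\frac{\beta N^2}2A_\varphi(m_x)+
\begin{cases}(\frac\beta2-1)\sum_i\varphi'(x_i)&\text{in (B)},\\ N\tr(\varphi(X)\nabla W)&\text{in (M)}.\end{cases}
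\]
The last term is at most $C_\varphi N^2(\vep+N^{-1})$ in absolute value. Moreover $|v|\le C_\varphi\sqrt N$, and $A_\varphi(m_x)$ is bounded by $C_\varphi$ and $C_\varphi N^{-1/2}$-Lipschitz. Taking $F=f^2A_\varphi(m_x)$ in \eqref{ibp} gives
\[
\int f^2A_\varphi^2\,dP\le C_\varphi(\vep+N^{-1})+C_\varphi N^{-3/2}\Big(\int f^2A_\varphi^2\,dP\Big)^{1/2}\EE^{1/2},
\]
and so
\begin{equation}\label{loop}
\int f^2A_\varphi(m_x)^2\,dP\le C_\varphi\big(\vep+N^{-1}+N^{-3}\EE\big).
\end{equation}

We also need the moment bound
\begin{equation}\label{moment}
\int f^2\,\frac{|x|^2}N\,dP\le C_1\big(1+N^{-3}\EE\big).
\end{equation}
It is trivial in model (M). In model (B), suppose first that $f$ has compact support. Then \eqref{ibp} holds with $v=x$ and $F=f^2$. By (H1), $v\cdot\nabla H-\dv v\ge cN|x|^2-CN^2$, while the right side of \eqref{ibp} is at most $2(\int f^2|x|^2dP)^{1/2}\EE^{1/2}$. This gives \eqref{moment}. The general case follows by truncation and Fatou's lemma.

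Now consider the set $\mathcal K$ of probability measures $\nu$ on $J$ such that
\[
\int u^2d\nu(u)\le4C_1\quad\text{and}\quad W_1((\zeta^{-1})_\#\nu,\sigma)\ge r/2 .
\]
It is compact for $W_1$, and by Lemma \ref{lem-unique} it contains no critical measure. Each $A_\varphi$ is continuous. So there are $\varphi_1,\dots,\varphi_n\in\mathcal T_J$, independent of $N$ and $W$, such that $\sum_jA_{\varphi_j}^2\ge1$ on $\mathcal K$. Consequently
\[
\mathbf 1_{\{d\ge r/2\}}\le\frac{|x|^2}{4C_1N}+\sum_{j=1}^nA_{\varphi_j}(m_x)^2 .
\]
Integrate against $f^2dP$ and use \eqref{loop} and \eqref{moment}. This proves \eqref{hardy} as soon as $(\vep+N^{-1})\sum_jC_{\varphi_j}\le\frac14$.

Finally, $V''$ is bounded below, so $\Hess H\ge-CN$ in both models. Applying \eqref{moment} to $f$ and to $1$, we get $W_2^2(f^2P,P)\le CN+CN^{-2}\EE$. By (F2),
\[
\ent_P(f^2)\le N^{-1}\EE+CN\,W_2^2(f^2P,P),
\]
and \eqref{defective} follows.
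\end{proof}

\subsection{Proof of Proposition \ref{prop-main}}
We glue the two regions as in the Lyapunov function method \cite{CGW}; see also the low temperature analysis of \cite{CS}. The defect $N^2$ in \eqref{defective} is exactly what \eqref{hardy} can absorb.

Let $N$ be large and $\vep$ small. Taking $f=1$ in \eqref{hardy} gives $P(\mathcal G)\ge\frac12$. Write $P_{\mathcal G}=P(\cdot\,|\mathcal G)$. Given $f$, put $h=f-P_{\mathcal G}(f)$ and $\EE=\EE_P(f)$. The Poincar\'e inequality implied by Lemma \ref{lem-local} gives
\begin{equation}\label{locP}
\int_{\mathcal G}h^2dP\le\frac CN\,\EE .
\end{equation}
Choose Lipschitz functions $\chi_1,\chi_2$ on $\rr_+$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_2=0$ on $[0,r/2]$ and $\chi_1=0$ on $[3r/4,\infty)$. Put $h_i=\chi_i(d)h$. Then
\[
\EE_P(h_i)\le2\EE+\frac CN\int_{\mathcal G}h^2dP\le C\EE .
\]

The function $h_1$ vanishes outside $\mathcal G$. By Lemma \ref{lem-local} and \eqref{locP},
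\[
\ent_P(h_1^2)=P(\mathcal G)\ent_{P_{\mathcal G}}(h_1^2)+\log\frac1{P(\mathcal G)}\int h_1^2dP\le\frac CN\,\EE .
\]
The function $h_2$ vanishes on $\{d<r/2\}$. So \eqref{hardy} gives $\int h_2^2dP\le CN^{-3}\EE$, and then \eqref{defective} gives $\ent_P(h_2^2)\le C\EE/N$.

Entropy is convex and homogeneous of degree one, hence subadditive. With (F4), we conclude that
\[
\ent_P(f^2)\le\sum_{i=1}^2\Big(\ent_P(h_i^2)+2\int h_i^2dP\Big)\le\frac CN\,\EE .
\]

Finitely many values of $N$ remain. For each of them, $H$ is the sum of a uniformly convex function and a function whose oscillation is bounded independently of $W$. Then (F1) and the Holley--Stroock perturbation lemma give a positive constant. This proves the proposition, and with it Theorem \ref{thm1}(1).\qed

\section{Multi-matrix models: proof of Theorem \ref{thm2}}

We now regard each matrix as one particle. As in \cite{GLWZ}, we combine a uniform inequality for the conditional laws with the smallness of the off-diagonal blocks of the Hessian. Criteria of this kind are due to Zegarlinski \cite{Zeg} and to Otto and Reznikoff \cite{OR}. Since our state space has a boundary, we give a direct argument based on Marton's coupling \cite{Mar}.

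Write $P=P_{N,k}$, and let $P_i(\cdot|X)$ be the conditional law of $X_i$ given the other matrices. Each $P_i(\cdot|X)$ is an instance of model (M). By Proposition \ref{prop-main}, its log-Sobolev constant is at least $\rho_0N$ for some $\rho_0=\rho_0(V,\ell)>0$, provided $\vep\le\vep_0$. We take $\vep=\min(\vep_0,\rho_0/2)$. By (F3), every probability measure $g^2P_i$ with $g$ Lipschitz satisfies
\begin{equation}\label{WI}
W_2(g^2P_i,P_i)\le\frac2{\rho_0N}\,\EE_{P_i}(g)^{1/2}.
\end{equation}
The logarithm of the density of $P_i(\cdot|X')$ with respect to $P_i(\cdot|X)$ has gradient bounded by $N\sum_{j\ne i}\kappa_{ij}|X_j-X_j'|$. So \eqref{WI} gives
\begin{equation}\label{dob}
W_2\big(P_i(\cdot|X),P_i(\cdot|X')\big)\le\frac1{\rho_0}\sum_{j\ne i}\kappa_{ij}|X_j-X'_j| .
\end{equation}

It suffices to prove \eqref{LSI} for Lipschitz $f>0$ with $\int f^2dP=1$. Let $Q=f^2P$, with conditional laws $Q_i(\cdot|X)$. Let $(X,X')$ be an optimal coupling of $Q$ and $P$, and put $d_i=(\ee|X_i-X_i'|^2)^{1/2}$.

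Fix $i$, and resample the pair $(X_i,X_i')$ from an optimal coupling of $Q_i(\cdot|X)$ and $P_i(\cdot|X')$. The result is again a coupling of $Q$ and $P$, and the other coordinates are unchanged. By optimality,
\[
d_i^2\le\ee\,W_2^2\big(Q_i(\cdot|X),P_i(\cdot|X')\big).
\]
The triangle inequality through $P_i(\cdot|X)$, together with \eqref{WI} and \eqref{dob}, yields
\[
d_i\le\frac2{\rho_0N}\Big(\int|\nabla_if|^2dP\Big)^{1/2}+\frac1{\rho_0}\sum_j\kappa_{ij}d_j .
\]
The matrix $(\kappa_{ij})$ has Euclidean operator norm at most $\vep\le\rho_0/2$. Hence
\[
W_2(Q,P)=\Big(\sum_id_i^2\Big)^{1/2}\le\frac4{\rho_0N}\,\EE_P(f)^{1/2}.
\]
The Hessian of the Hamiltonian of $P$ is at least $N(\inf V''-\vep)$, whatever $k$ is. So (F2) gives $\ent_P(f^2)\le C\EE_P(f)/N$ with $C$ independent of $N$ and $k$.\qed

\section{Free inequalities and necessity of the condition}

In this section we assume only (H1).

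\subsection{The limit $N\to\infty$}
The product measures used in \cite{GLWZ} are replaced here by $\beta$-ensembles with a modified potential. This device is due to Biane \cite{Biane} and to Hiai, Petz and Ueda \cite{HPU}.

\begin{lem}\label{lem-limit}
If the constant $\rho$ in \eqref{rho} is positive, then for every probability measure $\nu$,
\[
2\rho\,\oS(\nu)\le I_V(\nu),\qquad\rho\,W_2^2(\nu,\mu_V)\le2\,\oS(\nu).
\]
\end{lem}

\begin{proof}
Suppose first that $\nu$ has a compactly supported H\"older continuous density. Then $U_\nu=V-2\int\log|\cdot-y|\,d\nu(y)$ is $C^1$ and tends to $+\infty$ at infinity. Choose a smooth function $\theta$ with $\theta(t)\le t$, which equals $t$ for $t\le1+\max_{\supp\nu}U_\nu$ and is constant for large $t$. Put $\varphi=\theta\circ U_\nu$. Then $U_\nu-\varphi$ is nonnegative and vanishes on $\supp\nu$. So $\nu$ is the equilibrium measure of $V-\varphi$. Moreover $\varphi'=V'-2\HH\nu$ on $\supp\nu$.

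Let $Q_N=f_N^2P_N$ be the $\beta$-ensemble with potential $V-\varphi$, so that $f_N^2$ is proportional to $\exp(\frac{\beta N}2\sum_i\varphi(x_i))$. We use \cite[Theorem 2.6.1]{AGZ} for the potentials $V$ and $V-\varphi$. It states that $m_x$ converges weakly in probability to the equilibrium measure, and that $-\frac2{\beta N^2}\log Z_N$ converges to the minimal energy. It follows that
\begin{align*}
\frac2{\beta N^2}\ent_{P_N}(f_N^2)&\longrightarrow\nu(\varphi)+\Sigma_{V-\varphi}(\nu)-\Sigma_V(\mu_V)=\oS(\nu),\\
\frac{16}{\beta^2N^3}\,\EE_{P_N}(f_N)=\int m_x(\varphi'^2)\,dQ_N&\longrightarrow I_V(\nu).
\end{align*}
The first inequality now follows from \eqref{LSI}. For the second, note that $|x-x'|^2\ge NW_2^2(m_x,m_{x'})$. By lower semicontinuity of $W_2$, this gives $\liminf N^{-1}W_2^2(Q_N,P_N)\ge W_2^2(\nu,\mu_V)$, and we apply (F3).

For general $\nu$, we condition on $[-n,n]$ and then mollify. The left sides of both inequalities are weakly lower semicontinuous, so it suffices to control the right sides.

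Suppose $I_V(\nu)<\infty$, and let $p$ be the density of $\nu$. In each of the two steps, the approximating densities satisfy $p_n\to p$ in $L^3$ and $V'\sqrt{p_n}\to V'\sqrt p$ in $L^2$. Since $\HH$ is bounded on $L^3$ and $\sqrt{p_n}\to\sqrt p$ in $L^6$, we also have $\sqrt{p_n}\,\HH p_n\to\sqrt p\,\HH p$ in $L^2$. So $I_V$ converges.

Suppose $\Sigma_V(\nu)<\infty$. Under conditioning, the energy converges by dominated convergence. Under mollification, $\int Vd\nu$ converges, and the logarithmic energy does not increase because it is convex and translation invariant.
\end{proof}

\subsection{Multiple zeros}

\begin{lem}\label{lem-nec}
If (H2) fails, then \eqref{freeLSI} fails for every $\rho>0$.
\end{lem}

\begin{proof}
After a translation we may assume that $R_V(0)=R_V'(0)=0$. Let $p$ be the density of $\mu_V$.

We claim that $R_V''(0)\ge0$. Otherwise, by \eqref{curve}, near $0$ the function $p$ is $|x|$ times a smooth positive function, while $\HH p=V'/2$ is smooth. But $p=-\pi^{-2}\HH(\HH p)$, and the Hilbert transform of an $L^2$ function is smooth wherever that function is smooth. This contradiction proves the claim. By \eqref{curve}, we therefore have
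\begin{equation}\label{small}
p(x)=o(|x|),\qquad U'(x)=O(|x|)\qquad(x\to0).
\end{equation}

Let $\gamma$ be a smooth probability density supported in $[-1,1]$, and let $\gamma_\delta=\delta^{-1}\gamma(\cdot/\delta)$. Consider
\[
\nu_\delta=(1-\delta^2)\mu_V+\delta^2\gamma_\delta .
\]
Expand the energy around $\mu_V$. Since $U\ge0$ and $p$ is bounded,
\[
\oS(\nu_\delta)=\delta^2\int U\gamma_\delta\,dx-\delta^4\iint\log|x-y|\,d(\gamma_\delta-\mu_V)^{\otimes2}\ge\delta^4\Big(\log\frac1\delta-C\Big).
\]

On the other hand,
\[
V'-2\HH\nu_\delta=U'-2\delta^2(\HH\gamma_\delta-\HH\mu_V),
\]
where $\HH\mu_V$ is bounded and $|\HH\gamma_\delta(x)|\le C/(\delta+|x|)$. By \eqref{small}, this expression is $O(\delta)$ on $[-\delta,\delta]$. Also $U'=0$ on $\supp\mu_V$. Using \eqref{small} once more,
\[
I_V(\nu_\delta)\le C\delta^4+C\delta^4\int\frac{p(x)}{(\delta+|x|)^2}\,dx=o\Big(\delta^4\log\frac1\delta\Big).
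\]
Hence $I_V(\nu_\delta)/\oS(\nu_\delta)\to0$ as $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}(2) and Theorem \ref{thm3}}
Suppose that (H2) fails. By Lemma \ref{lem-nec}, \eqref{freeLSI} fails for every $\rho>0$. By Lemma \ref{lem-limit}, the constant \eqref{rho} is then zero. This is Theorem \ref{thm1}(2).

Suppose that (H2) holds. By Theorem \ref{thm1}(1), the constant \eqref{rho} is positive, and Lemma \ref{lem-limit} gives \eqref{freeLSI} and the transport inequality. Along a dissipative solution, $\oS(\nu_t)$ is nonincreasing, so \eqref{freeLSI} gives
\[
\big(1+2\rho(t-s)\big)\,\oS(\nu_t)\le\oS(\nu_s),\qquad0\le s\le t.
\]
Iterating over $n$ equal subintervals of $[0,t]$ and letting $n\to\infty$, we get $\oS(\nu_t)\le e^{-2\rho t}\,\oS(\nu_0)$. The bound on $W_2(\nu_t,\mu_V)$ follows from the transport inequality.\qed

\end{document}
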